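\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\T}{\mathbf T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\dto}{\dashrightarrow}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Arithmeticity of birational actions]{Arithmeticity of birational actions of abelian groups of maximal rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the actions of $\Z^{n-1}$, $n\ge3$, by birational transformations of an $n$-dimensional complex projective variety for which the degree grows exponentially with the word length. Every such action is birationally conjugate to a monomial action on $(\C^*)^n$ or on its quotient by the inversion, or to an affine action on a cyclic quotient of an abelian variety. Neither regularity nor an invariant measure is assumed. It follows that the dynamical degrees are algebraic units, that for $n\ge6$ only the monomial models occur in the Cremona group, and that there are no such actions by polynomial automorphisms of $\C^n$.
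\end{abstract}
\maketitle

\section*{Introduction}

Let $X\subset\PP^r$ be a smooth complex projective variety of dimension $n$ with hyperplane class $H$. For a birational transformation $g\in\Bir(X)$ put $\deg_pg=(g^*H)^p\cdot H^{n-p}$, computed on a resolution of the graph, and $\deg g=\deg_1g$. The \emph{dynamical degrees} $\lambda_p(g)=\lim(\deg_pg^k)^{1/k}$ are invariant under birational conjugacy \cite{DS3}. We call a subgroup $G\subset\Bir(X)$ a \emph{maximal rank birational action} if
\begin{enumerate}
\item $G$ is isomorphic to $\Z^{n-1}$, and
\item $\inf\{\lambda_1(g): g\in G,\ g\ne\Id\}>1$.
\end{enumerate}
By Section~\ref{sdeg}, the second condition says that $\deg g$ grows exponentially with the word length of $g$, and no free abelian group of larger rank satisfies it.

Katok and Rodriguez Hertz \cite{KRH}, building on \cite{KKRH}, studied smooth actions of $\Z^{n-1}$ on real $n$-manifolds, $n\ge3$. They assumed an ergodic invariant measure for which every non-identity element of the suspension has positive entropy. Their conclusion is that, up to a finite permutation, the action is measurably isomorphic to an affine action on $\mathbb T^n$ or on $\mathbb T^n/\pm\Id$.

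In complex geometry, Dinh and Sibony \cite{DS2} proved the bound $n-1$ for the rank of a commutative group of positive entropy \emph{automorphisms} of a compact K\"ahler manifold, and asked for a description of the extremal case. Zhang \cite{Zh}, who pointed out the analogy with \cite{KRH}, showed that a projective manifold of dimension at least three with such a group is birational to a quotient of an abelian variety, provided it is not rationally connected. See also \cite{DHZ,Zho}.

The arguments for automorphisms use the action of $G$ on the cohomology of $X$ and the invariance of the Chern classes. Both are lost for birational maps. New examples also appear: the complexifications of the real models of \cite{KRH} are groups of monomial maps.

We show that these are the only new examples. The proof goes through ergodic theory. We construct an invariant measure from algebraic points of small height, run a holomorphic version of the scheme of \cite{KRH} for this measure, and prove that the resulting uniformization is algebraic. The theorem may also be viewed as an invertible counterpart of the theorems of Fatou, Julia and Ritt on commuting rational functions, which were extended to endomorphisms of $\PP^n$ in \cite{DS1}.

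\section{Formulation of results}

\subsection{The arithmeticity theorem}
An \emph{affine transformation} of a commutative algebraic group is a group automorphism followed by a translation. On $(\C^*)^n$ these are the invertible monomial maps, with arbitrary non-zero coefficients.

\begin{thm}\label{main}
Let $G$ be a maximal rank birational action on a smooth complex projective variety $X$ of dimension $n\ge3$. Then there exist:
\begin{itemize}
\item an algebraic group $\T$, which is either $(\C^*)^n$ or an abelian variety;
\item a finite cyclic group $F$ of automorphisms of $\T$;
\item a rational map $\pi:\T\dto X$ that induces a birational map $\T/F\dto X$;
\end{itemize}
such that
\begin{enumerate}
\item every $g\in G$ lifts to an affine transformation $\tilde g$ of $\T$, that is, $\pi\circ\tilde g=g\circ\pi$;
\item the linear parts of the lifts generate a number field $\KK\subset\operatorname{End}(\T)\otimes\Q$ with exactly $n$ archimedean places, they form a subgroup of finite index in its group of units, and $F$ consists of roots of unity of $\KK$;
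\item if $\T=(\C^*)^n$, then $\KK$ is totally real of degree $n$, and $F$ is trivial or is generated by the inversion;
\item no proper subvariety of $\T$ of positive dimension has a finite orbit under the group of lifts.
\end{enumerate}
\end{thm}

\begin{rem}
Both types occur in every dimension. The units of a totally real field of degree $n$ give a subgroup $\Z^{n-1}\subset GL(n,\Z)$. It acts on $(\C^*)^n$ and on the $n$-th power of any elliptic curve. H\'enon maps show that the theorem fails for $n=2$.
\end{rem}

\begin{rem}
For $n=3$ the theorem describes all actions of $\Z^2$ on threefolds with exponential degree growth.
\end{rem}

\begin{rem}
The uniformity in condition (2) of the definition plays the role of the hypothesis on the suspension in \cite{KRH}. It holds in all the models. We do not address whether it follows from the inequality $\lambda_1(g)>1$ for all $g\neq\Id$.
\end{rem}

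\subsection{Corollaries from arithmeticity}

\subsubsection{Dynamical degrees}
A single birational map of $\PP^3$ may have a transcendental dynamical degree \cite{BDJK}. This cannot happen inside a maximal rank action.

\begin{coro}
In the setting of Theorem~\ref{main}, let $u\in\KK$ be the linear part of a lift of $g$, and let $|u|_1\ge\dots\ge|u|_n$ be its moduli at the archimedean places. Then $\lambda_p(g)=(|u|_1\cdots|u|_p)^d$, where $d=1$ for $(\C^*)^n$ and $d=2$ for an abelian variety. In particular $\lambda_p(g)$ is an algebraic unit.
\end{coro}

\begin{proof}
Generically finite semi-conjugacies preserve dynamical degrees \cite{DN}. For monomial maps the formula is in \cite{FW}. For abelian varieties it is read off from the action on constant forms.
\end{proof}

\subsubsection{The Cremona group}
In large dimension we are left with exactly the two models of \cite{KRH}.

\begin{coro}
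Let $n\ge6$. Every maximal rank birational action on $\PP^n$, or on any uniruled variety of dimension $n$, is birationally conjugate to a monomial action on $(\C^*)^n$ or on its quotient by the inversion.
\end{coro}

\begin{proof}
Suppose that $\T$ is an abelian variety. Let $\gamma\in F$ be non-trivial. As $\Id-\gamma$ is an isogeny, the eigenvalues of $\gamma$ are $e^{2\pi ia_j}$ with $0<a_j<1$, and $\prod_j(2\sin\pi a_j)^2=\deg(\Id-\gamma)\ge1$. By concavity, $\log(2\sin\pi a)\le\pi\sqrt3\,(a-1/6)$. Hence $\sum a_j\ge n/6\ge1$. By the Reid--Tai criterion (see \cite{KL}), $\T/F$ has canonical singularities. Its canonical divisor is torsion, so it is not uniruled.
\end{proof}

\subsubsection{Polynomial automorphisms}
The next statement corresponds to the exclusion of spheres in \cite{KRH}.

\begin{coro}
For $n\ge3$ there is no maximal rank action by polynomial automorphisms of $\C^n$.
\end{coro}

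\begin{proof}
Suppose that $G$ is such an action. First, no irreducible hypersurface $\{P=0\}\subset\C^n$ has a finite $G$-orbit. Otherwise a subgroup of finite index multiplies $P$ by constants. By Theorem~\ref{main}(4) the function $P\circ\pi$ then has no zeros or poles, so it is a constant multiple of a character of $\T$. This character is fixed by a unit $u\ne1$ of $\KK$, hence is trivial, and $P$ is constant.

The branch divisor of the normalization of $\C^n$ in the field $\C(\T)$ is $G$-invariant, so it is empty. By purity of the branch locus and simple connectivity of $\C^n$, the map $\pi$ is birational. Thus $\T=(\C^*)^n$. The hypersurfaces of $\C^n$ along which some character of $\T$ has a zero or a pole form a finite invariant set, which is again empty. So the characters are non-vanishing polynomials, hence constants. This is absurd.
\end{proof}

\subsection{Structure of the proof}
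Section~\ref{smeasure} computes the degrees of all elements of $G$ up to a bounded factor. This is the eigenclass argument of \cite{DS2}, carried out with the b-divisors of Dang and Favre \cite{DF}. We then average Galois orbits of periodic points to get an invariant measure. The Liouville inequality shows that this measure integrates the logarithms of rational functions, and an auxiliary polynomial shows that it has large entropy. Heights were used to control indeterminacy on surfaces by Jonsson and Reschke \cite{JR}.

Section~\ref{saffine} constructs affine structures on stable manifolds as in \cite{KRH}. The conditional measures are shown to be products by the argument of Einsiedler and Katok \cite{EK}, combined with a version of the time change of \cite{KKRH}. We do not need absolute continuity. Instead, theorems on separately analytic functions assemble the affine structures into a meromorphic map $\C^n\dto X$. Extension theorems play a related role for surfaces in \cite{CD}.

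Section~\ref{sarith} studies the deck group of this map, which is the homoclinic group of \cite{KRH}. Section~\ref{sproof} uses the degree estimate to show that the map is algebraic.

\section{Degrees and the invariant measure}\label{smeasure}

\subsection{Degrees}\label{sdeg}
In this subsection we work over a countable algebraically closed field of definition of $X$ and $G$.

A \emph{b-divisor class} is an element of $\varprojlim N^1(X')_\R$, where $X'\to X$ runs over the smooth birational models. This space has the product topology, and $\Bir(X)$ acts on it continuously. A class is \emph{nef} if it is a limit of classes pulled back from nef classes on single models. We write $a\le b$ if $b-a$ is pseudo-effective on every model.

By \cite{DF}, every nef class is a decreasing limit of classes pulled back from nef classes on models, and intersection numbers extend to nef classes by continuity along decreasing sequences. The extension is symmetric, multilinear, monotone and $\Bir(X)$-invariant. Two classical facts pass to the limit.
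\begin{itemize}
\item Siu's inequality: $(b^n)\,a\le n\,(a\cdot b^{n-1})\,b$ for nef $a,b$.
\item The Hodge index theorem: if $\Omega$ is a product of $n-2$ nef classes, the form $(a,b)\mapsto a\cdot b\cdot\Omega$ has at most one positive direction on the span of finitely many nef classes.
\end{itemize}
Put $|c|=c\cdot H^{n-1}$. By Siu's inequality, $0\le c\le C|c|H$ for nef $c$. So the nef classes with $|c|=1$ form a compact convex set, and $\deg(gg')\le C\deg g\deg g'$.

Let $G\cong\Z^k$ satisfy condition (2). An \emph{eigenclass} is a nef class $c\ne0$ with $g^*c=e^{\chi(g)}c$ for all $g\in G$. Its \emph{character} $\chi$ extends to a linear form on $G_\R=G\otimes\R$.

\begin{lem}\label{eigen}
\begin{enumerate}
\item $\log\lambda_1(g)$ is the maximum of $\chi(g)$ over all characters.
\item If $j\le n$ and $c_1,\dots,c_j$ are eigenclasses with distinct characters, then $c_1\cdots c_j\cdot H^{n-j}>0$.
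\end{enumerate}
\end{lem}

\begin{proof}
(1) The inequality $c\le CH$ gives $\chi(g)\le\log\lambda_1(g)$. By submultiplicativity, $\deg g^m\ge C^{-1}\lambda_1(g)^m$. Hence the classes $c_t=\sum_{m\ge0}t^m(g^m)^*H$ satisfy $|c_t|\to\infty$ as $t\uparrow1/\lambda_1(g)$. Since $t\,g^*c_t=c_t-H$, any limit $c$ of $c_t/|c_t|$ satisfies $g^*c=\lambda_1(g)c$. The normalized nef solutions of this equation form a compact convex set. Apply Tychonoff's theorem to the projective action of a generator of $G$, restrict to the eigenspace so obtained, and repeat with the other generators.

(2) We use induction on $j$. Put $a=c_{j-1}$, $b=c_j$ and $\Omega=c_1\cdots c_{j-2}$, and suppose that $ab\,\Omega H^{n-j}=0$. Then $ab\,\Omega\,\Omega'=0$ for every product $\Omega'$ of $n-j$ nef classes. Let $x_0,\dots,x_{n-j}$ be classes of the form $g^*H$. By the inductive hypothesis the ratio
\[
(a\,\Omega\,x_0\cdots x_{n-j})\big/(b\,\Omega\,x_0\cdots x_{n-j})
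\]
is finite and positive. By the Hodge index theorem, $a$ and $b$ are proportional modulo the kernel of the form defined by $\Omega\,x_1\cdots x_{n-j}$. So the ratio does not depend on $x_0$, and by symmetry it does not depend on any $x_l$. But applying $g^*$ to all the $x_l$ multiplies it by $e^{\chi_j(g)-\chi_{j-1}(g)}$. This is a contradiction.
\end{proof}

By invariance of intersection numbers, any $n$ distinct characters have sum zero. So there are at most $n$ characters. Their maximum is positive on $G_\R\setminus\{0\}$, because every ray passes arbitrarily close to non-zero points of $G$ and condition (2) holds. Hence $\log\lambda_1$ is comparable to the word length, and $k\le n-1$.

From now on $k=n-1$. There are then exactly $n$ characters $\chi_1,\dots,\chi_n$. Up to a factor, $\sum\chi_i=0$ is the only linear relation among them.

\begin{prop}\label{degrees}
Up to factors bounded independently of $g\in G$,
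\[
\deg_pg\asymp\max_{|I|=p}\ \exp\sum_{i\in I}\chi_i(g)=\lambda_p(g).
\]
Moreover, there is $f\in G$ such that $f^*H+(f^{-1})^*H-3H$ is big.
\end{prop}

\begin{proof}
The class $B=c_1+\dots+c_n$ has $B^n>0$, so $C^{-1}B\le H\le CB$. Therefore $g^*H$ is comparable, with the same constant, to $\sum e^{\chi_i(g)}c_i$. By invariance, $c_1\cdots c_n$ is the only non-zero monomial of degree $n$ in the $c_i$. This gives the formula. If all $|\chi_i(f)|$ are large, then $f^*H+(f^{-1})^*H\ge4H$.
\end{proof}

\subsection{Points of small height}
Fix $f$ as in Proposition~\ref{degrees}. Let $\FF=\Q(s_1,\dots,s_e)\subset\C$ be a field of definition of $X$ and $G$. Let $x_1,\dots,x_r\in\FF(X)$ be affine coordinates, and put $\cV=\operatorname{Spec}\Q[s,x]$. The group $G$ acts birationally on $\cV$ and fixes $s$. We write $h$ for the absolute logarithmic height.

A multiple of $f^*H+(f^{-1})^*H-3H$ has a non-zero section over $\FF$. On a projective model of $\cV$, its poles are removed by adding a multiple of the hyperplane class in the variables $s$. Hence, at the algebraic points of a dense open subset of $\cV$,
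\begin{equation}\label{height}
h(fx)+h(f^{-1}x)\ge3h(x)-Ch(s)-C.
\end{equation}
Inequalities of this kind go back to Silverman \cite{Si}.

Every dense open set $U\subset X_{\overline\FF}$ contains an entire periodic orbit of $f$. This is a theorem of Xie \cite{Xie}, and in our case the proof is short. Shrink $U$ so that $f^{\pm1}$ are regular on it and the above section does not vanish there. Spread out over a finitely generated ring. On a closed fibre, Hrushovski's theorem provides a periodic orbit inside $U$; see \cite{Am}. Let $m$ be its period. Its points are isolated among the fixed points of $f^m$. Indeed, for a curve of such points the degrees $d_j$ of the successive images would be periodic and would satisfy $d_{j+1}+d_{j-1}\ge3d_j>0$. Finally, an isolated solution of $n$ equations on a smooth scheme of relative dimension $n$ lifts to the generic fibre.

Call the functions $s_l$ and $x_l\circ g$, $g\in G$, \emph{orbit coordinates}.

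\begin{prop}\label{liouville}
There are a constant $C_0$ and a $G$-invariant probability measure $\nu$ on $\cV(\C)$ with the following property. Let $\xi_1,\dots,\xi_M$ be orbit coordinates. Let $P$ be an integer polynomial of degree at most $d$ in each of $M$ variables, and let $L$ be the sum of the moduli of its coefficients. If $P(\xi)\ne0$ in $\FF(X)$, then
\begin{equation}\label{liou}
\int\bigl|\log|P(\xi)|\bigr|\,d\nu\le2\log L+2C_0\,dM.
\end{equation}
\end{prop}

\begin{proof}
Let $S_j\subset G$ be the cube of radius $j$. Let $\cV_j$ be dense open subsets of $\cV$ which eventually avoid every proper subvariety defined over $\Q$. We may assume that $f^{\pm1}$ are regular and \eqref{height} holds on each $\cV_j$.

Choose a periodic orbit of $f$ on the generic fibre on which all $g\in S_{2j}$ are regular with values in $\cV_j$. These properties survive specialization of $s$ in a dense open set. By Noether normalization, the algebraic points $s$ of height at most some fixed constant are Zariski dense. Specializing at such a point gives a periodic point $p_j\in\cV(\overline\Q)$. For $g\in S_{2j}$ the point $gp_j$ is again periodic. Apply \eqref{height} at the point of largest height on its orbit. We find that all coordinates of $gp_j$ have height at most a constant $C_0$.

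Let $\nu_j$ be the average over $g\in S_j$ of the uniform measures on the Galois orbits of the points $gp_j$. For a non-zero algebraic number $\alpha$, the average of $|\log|\alpha||$ over its conjugates is at most $2h(\alpha)$. Also $h(P(\xi))\le\log L+d\sum h(\xi_l)$. So for given $P$ and $\xi$ the measure $\nu_j$ satisfies \eqref{liou} when $j$ is large.

In particular the sequence $\nu_j$ is tight. Let $\nu$ be a limit. By lower semicontinuity it satisfies \eqref{liou} for polynomials in $s$ and $x$, so it gives zero mass to proper subvarieties defined over $\Q$. Hence every $g\in G$ is continuous on an open set of full measure. Both the invariance of $\nu$ and \eqref{liou} in general now pass to the limit.
\end{proof}

\subsection{Entropy}
Fix $g\in G$. For $N\ge1$ let $\xi$ be the list of the $M=r(N+1)$ functions $x_l\circ g^k$, $0\le k\le N$.

\begin{lem}\label{monomials}
There is $d$, independent of $N$, such that the monomials in $\xi$ of degree at most $d$ in each variable span a subspace of $\C(X)$ of dimension at least $\deg g^N$.
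\end{lem}

\begin{proof}
Write $x_l\circ g=p_l/q$ with polynomials $p_l$ and $q$. Choose $r-n$ polynomials that vanish on $X$ and have independent differentials at its general point. Consider the following $M$ equations $Q_1=\dots=Q_M=0$ in $(x^{(0)},\dots,x^{(N)})\in\C^M$:
\begin{itemize}
\item these $r-n$ equations, and $n-1$ general affine equations, on $x^{(0)}$;
\item the equations $q(x^{(k)})\,x_l^{(k+1)}=p_l(x^{(k)})$ for $0\le k<N$;
\item one general affine equation on $x^{(N)}$.
\end{itemize}
By Bertini's theorem, the system has $\deg g^N$ non-degenerate solutions that are orbit segments in $X$.

Let $a$ be one of them. Write $Q_k=\sum_lB_{kl}(y)(y_l-a_l)$, where $B_{kl}$ has bounded degree, involves only the variables of $Q_k$, and is zero unless $Q_k$ involves $y_l$. Then $\det B$ is non-zero at $a$ and vanishes at every other solution. Each variable occurs in a bounded number of equations, so $\det B$ has bounded degree in each variable. The polynomials obtained for different $a$ are linearly independent on $X$.
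\end{proof}

\begin{prop}\label{entropy}
Almost every $g$-ergodic component of $\nu$ has entropy at least $\log\lambda_1(g)$.
\end{prop}

\begin{proof}
Suppose not. Then there are $\eta,\eta'>0$ with $\eta+\eta'<\log\lambda_1(g)$ and an invariant set $Y$ of measure $2\beta>0$ on which all components have entropy less than $\eta$. Fix $\delta>0$ so small that, for large $N$, there are at most $e^{\eta'N}$ monomials of total degree at most $\delta N$ in $M$ variables.

Let $\epsilon\in(0,1)$. Partition $\PP^1(\C)$ into finitely many sets, each lying in $\{|t|\le1\}$ and having diameter at most $\epsilon$ for one of the two coordinates $t=x^{\pm1}$. Products of these sets will be called cells. By the Shannon--McMillan--Breiman theorem, for large $N$ there is $Y_N\subset Y$ with $\nu(Y_N)\ge\beta$ such that $\xi(Y_N)$ meets at most $e^{\eta N}$ cells of $(\PP^1)^M$. Mark a point in each of these cells.

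By Lemma~\ref{monomials}, choose $J=\deg g^N$ linearly independent monomials. For a combination $P$ of them with coefficients $0,\pm1$ put
\[
\|P\|=|P(\xi)|\prod_l\max(1,|\xi_l|)^{-d}.
\]
On a cell, $\|P\|$ is the modulus of a polynomial in the local coordinates $t_l$. This polynomial has the same coefficients as $P$ and degree at most $d$ in each variable. Expand it at the marked point. The sum of the moduli of its Taylor coefficients is at most $(d+1)^M2^{dM}\le e^{C_1N}$.

To each of the $2^J$ combinations with coefficients $0,1$ assign its Taylor coefficients of order at most $\delta N$ at all marked points. To precision $e^{-N^2}$ these data take at most $\exp(5N^2e^{(\eta+\eta')N})$ values. For large $N$ this is less than $2^J$. Subtracting two combinations with the same data, we obtain $P$ with $P(\xi)\neq0$ and
\[
\|P\|\le e^{\eta'N-N^2}+e^{C_1N}\epsilon^{\delta N}\qquad\text{on }Y_N.
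\]
Thus $\int|\log\|P\||\,d\nu\ge\beta N(\delta\log(1/\epsilon)-C_1)-1$ for large $N$. By \eqref{liou} the same integral is at most $C_2N$. Neither $C_1$ nor $C_2$ depends on $\epsilon$, so a small $\epsilon$ gives a contradiction.
\end{proof}

Let $\mu$ be a typical $G$-ergodic component of $\nu$. The coordinates $s$ are constant $\mu$-almost everywhere, and their values define an embedding $\FF\to\C$. It extends to an automorphism of $\C$. The hypotheses and the conclusions of Theorem~\ref{main} are invariant under automorphisms of $\C$, so we may assume that this embedding is the original one. We have obtained an ergodic $G$-invariant probability measure $\mu$ on $X(\C)$ such that:
\begin{itemize}
\item[(M1)] $\log\dist(\cdot,\Delta)\in L^1(\mu)$ for every hypersurface $\Delta$ defined over $\FF$;
\item[(M2)] for every $g\in G$, almost every $g$-ergodic component of $\mu$ has entropy at least $\log\lambda_1(g)$.
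\end{itemize}

\section{Affine structures and holonomies}\label{saffine}

\subsection{Lyapunov exponents}
Each $g\in G$ is an open embedding outside a hypersurface $\Delta$ defined over $\FF$. By the \L ojasiewicz inequality, the first two derivatives of $g$ at $x$, and of $g^{-1}$ at $gx$, are bounded by a negative power of $\dist(x,\Delta)$. Together with (M1), this places $(g,\mu)$ in the setting of Pesin theory for maps with singularities \cite{KS,dT,BRHW}. We use the following results, always for one element $g$ at a time:
\begin{itemize}
\item the theorem of Oseledets and the inequality of Ruelle;
\item the stable manifold theorem, the stable manifolds being complex here;
\item the formula of Ledrappier and Young \cite{LY}, in the generality of \cite{BRHW}: if there is a single positive exponent, the entropy is its product with the pointwise dimension of the unstable conditional measures.
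\end{itemize}

The Oseledets splittings of the elements of $G$ have a common invariant refinement $T_xX=\bigoplus E_i(x)$. The exponent $\theta_i(g)$ of $g$ on $E_i$ is the mean of $\log|\det Dg|_{E_i}|$ divided by $\dim_\C E_i$. So it is a linear function of $g$.

By (M2) and Ruelle's inequality, at each non-zero point of $G_\R$ some $\theta_i$ is positive. Hence there are exactly $n$ exponents, each $E_i$ is a complex line, and the unique linear relation among the $\theta_i$ has positive coefficients. In particular any $n-1$ of them are independent.

Below, $I$ denotes a non-empty proper subset of $\{1,\dots,n\}$, and $E_I=\bigoplus_{i\in I}E_i$. The complement of $\{i\}$ is written $\hat\imath$. An element $g$ has \emph{type} $I$ if $\theta_i(g)<0$ for $i\in I$ and $\theta_i(g)>0$ otherwise. All types occur.

We denote by $R$ a $G$-invariant set of full measure, at whose points all elements of $G$ are local biholomorphisms. It will be reduced several times. A \emph{Luzin set} is a compact set $\cL\subset R$ on which each of the countably many measurable objects considered so far is continuous and each Pesin estimate is uniform. By the ergodic theorem we may assume the following. For any $g$ and any finitely many points of $R$, there is a Luzin set which their $g$-orbits visit simultaneously infinitely often. We call such moments \emph{Luzin times}.

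We also use a standard consequence of recurrence: a $g$-invariant measurable section of a bundle with non-zero exponents vanishes almost everywhere.

\subsection{Affine structures}

\begin{prop}\label{affine}
There are measurable families of meromorphic maps $\Psi^I_x:E_I(x)\dto X$, $x\in R$, with the following properties.
\begin{enumerate}
\item $\Psi_x^I$ is holomorphic at $0$, $\Psi^I_x(0)=x$, and $D_0\Psi^I_x$ is the inclusion. For $I'\subset I$ the map $\Psi_x^{I'}$ is the restriction of $\Psi_x^I$.
\item $g\circ\Psi^I_x=\Psi^I_{gx}\circ D_xg$ for all $g\in G$.
\item Let $g$ have type $I$ and let $y\in R$. Then $\dist(g^kx,g^ky)\to0$ exponentially if and only if $y=\Psi^I_x(v)$ for some $v$ at which $\Psi^I_x$ is holomorphic. This $v$ is unique, and we write $y=x+v$.
\item If $y=x+v$, then $\tau=D_v\Psi^I_x$ maps $E_i(x)$ isomorphically onto $E_i(y)$ for each $i\in I$, and $\Psi^I_x(v+w)=\Psi^I_y(\tau w)$.
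\end{enumerate}
\end{prop}

\begin{proof}
For each $j$ fix $f_j\in G$ of type $\hat\jmath$ whose negative exponents have ratios less than $3/2$. Identify the local stable manifolds of $f_j$ with balls in $E_{\hat\jmath}$ by Pesin charts. By the pinching condition, the maps $(D_xf_j^k)^{-1}\circ f_j^k$ converge geometrically on the local stable manifold of $x$. The inverse of the limit is a germ $\Psi_x^{\hat\jmath}$ which satisfies (2) for $f_j$. It is an embedding of a ball whose radius varies slowly along $f_j$-orbits. The formula $\Psi_x=f_j^{-k}\circ\Psi_{f_j^kx}\circ D_xf_j^k$ extends it meromorphically to $E_{\hat\jmath}(x)$.

For $I\subset\hat\jmath$, there is only one measurable $f_j$-equivariant family of germs $(E_I(x),0)\to(X,x)$ tangent to the inclusion. Indeed, the first Taylor coefficient at which two families differ is an invariant section of $\operatorname{Sym}^mE_I^*\otimes TX$ with $m\ge2$, and all exponents of this bundle are positive. This uniqueness gives (1) and (2).

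Let $g$ have type $I$. The same argument, applied to $\operatorname{Sym}^mE_I^*\otimes(TX/E_I)$, shows that the germ $\Psi_x^I$ parametrizes the local stable manifold of $g$. Statement (3) follows by applying $g^k$ at a large Luzin time.

For (4), take Luzin times $k$ for $x$ and $y$. The local stable manifolds of $g^kx$ and $g^ky$ overlap. So the maps $\sigma_k=(\Psi_{g^ky}^I)^{-1}\circ\Psi^I_{g^kx}$ are defined on a fixed ball and have bounded derivatives. Near $v$ we have $\Psi_x^I=\Psi_y^I\circ\sigma$, where
\[
\sigma=(D_yg^k)^{-1}\circ\sigma_k\circ D_xg^k.
\]
Hence the coefficient of $w^a$ in the $i$-th component of $\sigma(v+w)$ vanishes whenever $\sum_la_l\theta_l(g)<\theta_i(g)$. For every monomial other than $1$ and $w_i$, this inequality holds for some $g$ of type $I$. Since $\sigma$ does not depend on $g$, it is affine with diagonal linear part.
\end{proof}

Let $y=x+v$ with $v\in E_i(x)$. Since $n\ge3$, the set $\{i,l\}$ is proper for every $l$. So we can define a diagonal isomorphism
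\[
\tau_{x,y}:T_xX\to T_yX,\qquad \tau_{x,y}|_{E_l}=D_v\Psi_x^{\{i,l\}}|_{E_l}.
\]
It is equivariant, and $\tau_{y,z}\tau_{x,y}=\tau_{x,z}$ for three points on one leaf in the direction $i$.

\subsection{Conditional measures}
The conditional measures of $\mu$ on local stable manifolds of an element of type $I$ define, in the usual way, Radon measures $\mu^I_x$ on $E_I(x)$. They are determined up to a scalar and are equivariant. For $y=x+v$, the measures $\mu_x^I$ and $\mu_y^I$ correspond under the affine map of Proposition~\ref{affine}(4). Given a set of full measure, for almost every $x$ and $\mu_x^I$-almost every $v$ the point $x+v$ is defined and belongs to that set.

Apply (M2) and the Ledrappier--Young formula to an element of type $\hat\imath$. We find that $\mu^i_x$ has positive pointwise dimension. In particular,
\begin{equation}\label{polar}
\mu^i_x\text{ gives zero mass to polar subsets of }E_i(x).
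\end{equation}

\begin{prop}\label{product}
For almost every $x$, the measure $\mu^I_x$ is proportional to $\prod_{i\in I}\mu^i_x$.
\end{prop}

\begin{proof}
Fix $i\in I$. For $y=x+v$ with $v\in E_I(x)$, let $m_{x,y}$ be the image of $\mu^i_y$ under the map $w\mapsto v_i+\tau^{-1}w$ from $E_i(y)$ to $E_i(x)$. These are the conditional measures of $\mu_x^I$ on the lines parallel to $E_i$. It suffices to show that $m_{x,y}$ is proportional to $\mu^i_x$ for typical $x$ and $y$.

\emph{Step 1: elements that are neutral on $E_i$.} Take $j\notin I$ and write $f=f_j$. For small $\epsilon>0$ use the norm $|u|'=\sum_{m\ge0}e^{\epsilon m}|Df^mu|$ on $E_i$. The function $\rho=-\log\|Df|_{E_i}\|'$ is integrable and is at least $\epsilon$. The group $G$ acts on $R\times\R$ by
\[
g(x,t)=\bigl(gx,\ t+\log\|D_xg|_{E_i}\|'\bigr)
\]
and preserves $\mu\times dt$. The set $Z=\{0\le t<\rho(x)\}$ is a fundamental domain for $f$, and it has finite measure.

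Choose $g\in G$ such that
\[
\kappa_l=\theta_l(g)-\theta_i(g)\theta_l(f)/\theta_i(f)<0\qquad\text{for all }l\in I\setminus\{i\}.
\]
For $z\in Z$ let $g_k(z)=f^{m_k(z)}g^k$ be the element of this form that takes $z$ into $Z$. The map $z\mapsto g_k(z)z$ preserves the measure on $Z$. Apply the ergodic theorem to $g$ at $x$ and to $f^{\pm1}$ at $g^kx$. We get $m_k/k\to-\theta_i(g)/\theta_i(f)$ and $k^{-1}\log\|Dg_k|_{E_l}\|\to\kappa_l$ in measure. Pass to a subsequence along which the convergence holds almost everywhere.

\emph{Step 2: simultaneous returns.} By equivariance it is enough to treat pairs $x,y$ chosen independently on a typical local leaf. Choose $t,t'$ uniformly in $[0,\epsilon]$, and put $g_k=g_k(x,t)$ and $g_k'=g_k(y,t')$. For each $k$, the probability that $g_kx\notin\cL$ or $g'_ky\notin\cL$ is at most a constant times $\int_{R\setminus\cL}\rho\,d\mu$. So almost surely there is a Luzin set $\cL$ that contains both $g_kx$ and $g_k'y$ for infinitely many $k$. We keep only these $k$.

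The norms of $D_xg_k$ and $D_yg'_k$ on $E_i$ are then bounded away from $0$ and $\infty$. Hence $D_xg_kv$ is bounded, and its components outside $E_i$ tend to zero. Fix $m$ so large that $v_k=D_x(f^mg_k)v$ lies well inside the ball on which $\Psi^I$ at $x_k=f^mg_kx$ is an embedding. Put $y_k=f^mg_ky=x_k+v_k$.

The maps $D_{v_k}\Psi_{x_k}^I$ and their inverses are bounded. By equivariance, the norm of $D_y(f^mg_k)$ on $E_i$ is also bounded away from $0$ and $\infty$. Now $f^mg_k$ differs from $g'_k$ by a power of $f$, and $g'_ky\in\cL$. So this power is bounded. Thus $x_k$ and $y_k$ stay in a finite union of translates of $\cL$.

\emph{Step 3: the limit.} Along a subsequence, $x_k\to x_\infty$ and $y_k\to y_\infty$ in $R$, with $y_\infty=x_\infty+v_\infty$ and $v_\infty\in E_i(x_\infty)$. We may also assume that $D_x(f^mg_k)|_{E_i}$ converges to an isomorphism. By equivariance and continuity, this isomorphism takes $\mu^i_x$ and $m_{x,y}$ to multiples of $\mu^i_{x_\infty}$ and $m_{x_\infty,y_\infty}$. The last two measures are proportional, because $x_\infty$ and $y_\infty$ lie on one leaf in the direction $i$.
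\end{proof}

\subsection{The developing map}
For $v\in E_i(x)$ such that $y=x+v$ is defined, we define a meromorphic map on the hyperplane $v+E_{\hat\imath}(x)$ by
\[
\Phi^i_x(v+w)=\Psi_y^{\hat\imath}(\tau_{x,y}w).
\]

\begin{lem}\label{agree}
Let $i\ne j$. For almost every $x$ and $\mu_x^i\times\mu_x^j$-almost every $(v,v')$, the maps $\Phi^i_x$ and $\Phi^j_x$ agree on $(v+E_{\hat\imath})\cap(v'+E_{\hat\jmath})$.
\end{lem}

\begin{proof}
By Proposition~\ref{product}, the points $y=x+v$, $y'=x+v'$ and $z=x+(v+v')$ are defined for almost every $(v,v')$. Let $I$ be the complement of $\{i,j\}$ and let $w\in E_I(x)$. By Proposition~\ref{affine}(4), the values of the two maps at $v+v'+w$ are
\[
\Psi_z^I(\tau_{y,z}\tau_{x,y}w)\qquad\text{and}\qquad\Psi_z^I(\tau_{y',z}\tau_{x,y'}w).
\]
On each line $E_l$ the two compositions differ by a scalar. This scalar does not change when an element of $G$ is applied to the four points. Iterate an element of type $\{i,j\}$. Along Luzin times the four points come together and the scalar tends to $1$. So it equals $1$.
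\end{proof}

We need two classical extension theorems; see \cite{JP,Siu}.

\emph{The cross theorem of Siciak and Zahariuta.} Let $A_1\subset\Delta_1$ and $A_2\subset\Delta_2$ be non-polar compact subsets of discs, and let $\Delta'$ be a polydisc. Let $\phi$ be a bounded separately holomorphic function on
\[
(A_1\times\Delta_2\times\Delta')\cup(\Delta_1\times A_2\times\Delta').
\]
Then, after polar subsets are removed from $A_1$ and $A_2$, it extends holomorphically to a neighborhood of this set.

\emph{The theorem of Levi and Rothstein.} Let $\phi$ be meromorphic on $U\times B$, where $U$ is a domain and $B\subset\C^m$ is a polydisc. Suppose that $\phi(z,\cdot)$ extends meromorphically to $\C^m$ for all $z$ in a non-pluripolar set. Then $\phi$ extends meromorphically to $U\times\C^m$.

\begin{prop}\label{develop}
After reducing $R$, there is a measurable family of meromorphic maps $\Phi_x:T_xX\dto X$, $x\in R$, such that
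\begin{enumerate}
\item $\Phi_x$ is holomorphic at $0$, $\Phi_x(0)=x$ and $D_0\Phi_x=\Id$;
\item $g\circ\Phi_x=\Phi_{gx}\circ D_xg$ for all $g\in G$;
\item if $y=x+v$ with $v\in E_i(x)$, then $\Phi_x(v+w)=\Phi_y(\tau_{x,y}w)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $x$ be a typical point of a Luzin set $\cL$. For $i=1,2$, restrict $\mu^i_x$ to the set of $v$ with $|v|\le\epsilon$ and $\Psi_x^i(v)\in\cL$, and let $A_i$ be the support of this restriction. It has positive measure, so by \eqref{polar} it is not polar.

Take a small polydisc $\Delta_1\times\Delta_2\times\Delta'$ in $T_xX$ and then a much smaller $\epsilon$. For $v\in A_i$, the map $\Phi_x^i$ is holomorphic on the part of $v+E_{\hat\imath}$ inside the polydisc. It takes values in a fixed bounded affine chart and depends continuously on $v$. By continuity, the conclusion of Lemma~\ref{agree} holds for all pairs in $A_1\times A_2$.

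The cross theorem gives a holomorphic map on $\delta\times\frac12(\Delta_2\times\Delta')$, where $\delta$ is a disc centred at a point of $A_1$. This map agrees with $\Phi^1_x$ and $\Phi_x^2$ over $A_1\cap\delta$ and $A_2$, up to polar sets. Its slices over these sets extend meromorphically to entire hyperplanes. Applying the theorem of Levi and Rothstein to the affine coordinates, we extend it first to $\delta\times E_{\hat1}(x)$ and then to $T_xX$. Call the result $\Phi_x$.

The map $\Phi_x$ agrees with $\Phi^1_x$ on a set of hyperplanes of positive $\mu_x^1$-measure. By Lemma~\ref{agree} and the identity theorem, we get first for $i\neq1$ and then for $i=1$:
\begin{equation}\label{char}
\Phi_x=\Phi^i_x\ \text{ on }v+E_{\hat\imath}(x)\quad\text{for $\mu^i_x$-almost every }v.
\end{equation}
For any one $i$, this property determines $\Phi_x$. Measurability, (2) and (3) follow.

Finally, consider the set of $y$ for which $\Phi_y$ is holomorphic at $0$. It is invariant. By (3) it contains $x+v$ for almost every $v\in A_1\cap\delta$, so it has positive and hence full measure. By \eqref{char} and (3), for almost every $y$ the map $\Phi_y$ restricts to $\Psi_y^{\hat\imath}$ on each coordinate hyperplane. This gives (1).
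\end{proof}

\section{The arithmetic structure}\label{sarith}

\subsection{A single developing map}
Write $x\sim y$ if $\Phi_y=\Phi_x\circ L$ for an affine isomorphism $L$ with diagonal linear part. This equivalence relation is preserved by $G$.

\begin{prop}\label{class}
Some equivalence class has positive measure.
\end{prop}

\begin{proof}
By Proposition~\ref{product}, for $\mu_x^I$-almost every $v$ we can pass from $x$ to $x+v$ through points of $R$, changing one coordinate at a time. So $x\sim x+v$ by Proposition~\ref{develop}(3). Let $R'$ be the set of those $x$ for which this holds for all $I$. It has full measure, and any two of its points on a common leaf are equivalent.

Choose $f\in G$ with $\chi_1(f)>0>\chi_i(f)$ for $i\ge2$ and with all $\theta_i(f)\ne0$. By Proposition~\ref{degrees}, $\lambda_1(f)$ is the largest dynamical degree of $f$. By \cite{DS3}, no invariant measure carried by well-defined orbits has entropy greater than $\log\lambda_1(f)$. So by (M2) almost every $f$-ergodic component of $\mu$ has maximal entropy.

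Fix $0<\kappa<\min|\theta_i(f)|$. The main theorem of Araujo, Lima and Poletti \cite{ALP} applies to maps with polynomial bounds near a singular set $\Delta$, such as $f$. It gives a countable topological Markov shift $\Sigma$, a subset $\Sigma^\#$ that carries all invariant probability measures, and a H\"older map $p:\Sigma\to X$. On $\Sigma^\#$ the map $p$ is finite-to-one and semi-conjugates the shift to $f$. The set $p(\Sigma^\#)$ carries every ergodic measure that integrates $\log\dist(\cdot,\Delta)$ and has no exponent in $[-\kappa,\kappa]$.

Finite-to-one maps preserve entropy. So almost every component of $\mu$ lifts to an ergodic measure of maximal entropy on $\Sigma$. By Gurevich's theorem \cite{Gu}, these measures are Markov and there are at most countably many of them. Hence there is a Markov measure $m$ with $p_*m\ll\mu$.

Choose two sequences independently with respect to $m$, conditioned to have a given zeroth symbol. Join the past of the first to the future of the second. The new sequence has the same law. So the images $x,y,z$ of the three sequences almost surely lie in $R'$. Since $p$ is H\"older, $z$ is exponentially asymptotic to $x$ in the past and to $y$ in the future. By Proposition~\ref{affine}(3), $x\sim z\sim y$. Fubini's theorem finishes the proof.
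\end{proof}

Let $R_0$ be such a class and let $G_0$ be its stabilizer, which has finite index in $G$. Fix $x\in R_0$, identify $\bigoplus E_i(x)$ with $\C^n$, and put $\Phi=\Phi_x$. For $y\in R_0$ choose measurably a diagonal affine map $L_y$ with $\Phi_y=\Phi\circ L_y$.

\subsection{The quotient}
Let $\tilde G$ be the group of diagonal affine maps $A$ of $\C^n$ such that $\Phi\circ A=g\circ\Phi$ for some $g\in G_0$. It maps onto $G_0$, because $L_{gy}\circ D_yg\circ L_y^{-1}$ is a lift of $g$. Let $\Gamma$ be the kernel, and let $\Lambda$ be the group of translations in $\Gamma$.

Since $\Phi$ is injective near $0$, the group $\Lambda$ is discrete. It is normal in $\tilde G$ and contains all commutators. Let $V$ be the real span of $\Lambda$, and put
\[
\T=\C^n/\Lambda,\qquad K=V/\Lambda,\qquad F=\Gamma/\Lambda.
\]
The map $\Phi$ descends to a meromorphic map $\pi:\T\dto X$.

\begin{prop}\label{group}
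\begin{enumerate}
\item $V=V_1\oplus\dots\oplus V_n$, where $V_i$ is a real subspace of the $i$-th axis of dimension $d_i\in\{1,2\}$.
\item After a change of origin, $\tilde G$ preserves $K$. The group $F$ is finite.
\item If $\tilde g$ is a lift of $g\in G_0$, its $i$-th eigenvalue has modulus $e^{\theta_i(g)}$, and
\begin{equation}\label{upper}
\log\lambda_1(g)\le\sum_id_i\max(\theta_i(g),0).
\end{equation}
\item Let $V'\subset V$ be a subspace, rational with respect to $\Lambda$ and invariant under the linear parts of a finite index subgroup of $\tilde G$. If $V'$ contains some $V_i$, then $V'=V$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Suppose that $\Lambda$ projects to zero on the $i$-th axis. Then $\tilde G$ acts on this axis through an abelian group of affine maps. Such a group preserves a vector field $\partial/\partial z_i$ or $(z_i-a)\,\partial/\partial z_i$. Pulling this field back by $L_y$ and evaluating at $0$ gives a $G_0$-invariant section of $E_i$ over $R_0$, which must vanish. So the $i$-th coordinate of $L_y(0)$ equals $a$ for almost every $y\in R_0$, whatever the choice of $L_y$. By Proposition~\ref{develop}(3) the measure $\mu_y^i$ is then an atom. This contradicts \eqref{polar}.

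Choose $g\in G_0$ with distinct non-zero exponents. At a large Luzin time $k$, the eigenvalues of $A=L_{g^ky}\circ D_yg^k\circ L_y^{-1}$ have distinct moduli, none equal to $1$. Every real subspace invariant under the linear part of $A$ is the sum of its projections to the axes. This proves (1).

(2) The group $\tilde G$ acts on $\C^n/V$ through an abelian group, and $A$ has a unique fixed point there. So this point is fixed by $\tilde G$. We put the origin on the corresponding coset of $V$.

By (1), $K$ lies in no proper analytic subset of $\T$. Hence it meets an open set on which $\pi$ is holomorphic and injective. The translates of this set by $F$ are pairwise disjoint. Since $F$ preserves the Haar measure of the compact group $K$, it is finite.

(3) As $F$ is finite, the moduli of the eigenvalues do not depend on the lift. Comparison with the lifts $L_{g^ky}\circ D_yg^k\circ L_y^{-1}$ at Luzin times shows that they equal $e^{\theta_i(g)}$. The map $y\mapsto L_y(0)$ is an equivariant injection of $R_0$ into $\T/F$. Since $A$ is hyperbolic on $\C^n/V$, recurrence shows that its image lies in $K/F$, up to a null set. So the entropy of $g$ on $R_0$ is at most the topological entropy of $\tilde g$ on $K$. Now (M2) gives \eqref{upper}.

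(4) As in (1), $V'=\bigoplus V_i'$. The action on $V'$ preserves a lattice, so $\sum(\dim V_i')\,\theta_i=0$. In the same way $\sum d_i\theta_i=0$. These two relations are proportional.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sproof}

So far $\T$ is only a complex Lie group and $\pi$ is only meromorphic. Call an index $a$ \emph{real} if $d_a=1$ and \emph{complex} otherwise. For real $a$, rescale the coordinate $z_a$ so that $V_a=\R$, and put $u_a=\operatorname{Im}z_a$. The $u_a$ are coordinates on $\T/K$, and $\tilde G$ acts on them by diagonal linear maps.

\subsection{Growth of the developing map}
Let $\omega$ be the Fubini--Study form on $X$. The pull-back $\Theta=\pi^*\omega$ is a closed positive $(1,1)$-current on $\T$ with integral cohomology class. It has no mass on proper analytic subsets.

\begin{lem}\label{mass}
For every compact $Q\subset\T$ there is $C$ such that, for every lift $\tilde g$ of an element $g\in G_0$, the mass of $\tilde g^*\Theta$ on $Q$ is at most $C\deg g$.
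\end{lem}

\begin{proof}
The current $g^*\omega$ on $X$ has mass $\deg g$. Hence $g^*\omega\le(\deg g)(C\omega+dd^c\psi)$, where $\psi$ is $C\omega$-plurisubharmonic and $\sup\psi=0$. Such functions form a bounded set in $L^1(X)$. The functions $\psi\circ\pi$ are non-positive and $C\Theta$-plurisubharmonic. They are bounded in $L^1$ on a ball where $\pi$ is an embedding, and therefore in $L^1_{loc}(\T)$. So the currents $C\Theta+dd^c(\psi\circ\pi)$ have locally bounded mass. They dominate $\tilde g^*\Theta/\deg g$.
\end{proof}

Let $\bar\Theta=\sum\Theta_{ab}\,i\,dz_a\wedge d\bar z_b$ be the average of $\Theta$ under translations by $K$. Its coefficients are distributions in $u$ alone. Closedness gives $\partial\Theta_{ab}/\partial z_c=\partial\Theta_{cb}/\partial z_a$ and the conjugate identities. This has two consequences.
\begin{itemize}
\item $\Theta_{ab}$ is constant if $a$ or $b$ is complex.
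\item On the real indices, $\operatorname{Re}\Theta_{ab}=\partial^2\varphi/\partial u_a\partial u_b$ for some function $\varphi(u)$. It is convex because $\bar\Theta$ is positive.
\end{itemize}

\begin{lem}\label{lipschitz}
The function $\varphi$ is globally Lipschitz.
\end{lem}

\begin{proof}
Let $a$ be real. Choose $g\in G_0$ of type $\hat a$ and put $t=e^{\theta_a(g)}$. By \eqref{upper} and Proposition~\ref{degrees}, $\deg g^k\le Ct^k$. Averaging over $K$ commutes with $\tilde g^*$. So by Lemma~\ref{mass}, the measure $\partial_{u_a}^2\bigl(t^{-k}\varphi(\tilde g^ku)\bigr)$ has bounded mass on the cube $\max|u_b|<1$.

By Fubini's theorem there is $u^{(k)}$ in this cube, with zero $a$-th coordinate, such that the slope of $s\mapsto\varphi(se_a+\tilde g^ku^{(k)})$ varies by at most $C$ on $|s|<t^k$. Now $\tilde g^ku^{(k)}\to0$. In the limit, $\varphi$ has bounded slope on the $a$-th axis. A convex function with at most linear growth on every axis has at most linear growth everywhere, and so it is Lipschitz.
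\end{proof}

\begin{prop}\label{algebraic}
The group $\T$ is an abelian variety or is isomorphic to $(\C^*)^n$, and $\pi$ is rational.
\end{prop}

\begin{proof}
Suppose that all indices are complex. Then $\T$ is a compact torus with a dominant meromorphic map to $X$. So it has algebraic dimension $n$ and is an abelian variety, and $\pi$ is rational.

Suppose that some index is real. Average $\bar\Theta$ over larger and larger cubes of translations in $u$. By Lemma~\ref{lipschitz}, the coefficient $\Theta_{aa}$ tends to zero for every real $a$. By positivity, so do all $\Theta_{ab}$ with $a$ or $b$ real. The limit is therefore the constant form
\[
\Theta_\infty=\sum_{a,b\text{ complex}}\Theta_{ab}\,i\,dz_a\wedge d\bar z_b .
\]
It is cohomologous to $\Theta$, so its restriction to $V$ is integral on $\Lambda$. The kernel of this restriction is a rational subspace that contains $V_a$ for every real $a$. The smallest rational subspace with this property is invariant, so by Proposition~\ref{group}(4) it equals $V$. Hence $\Theta_\infty=0$. On the other hand $\Theta$ is strictly positive on an open set, so $\Theta_{bb}>0$ for every complex $b$. Thus there are no complex indices.

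Now $\Lambda$ is a lattice in $\R^n$, and a basis of it identifies $\T$ with $(\C^*)^n$. Let $w_1,\dots,w_n$ be the coordinates, and let $\omega_l$ be the Fubini--Study form in $w_l$. The forms $\omega_l$ are $K$-invariant and $\varphi$ is Lipschitz. Hence for every $j$
\[
\int_\T\Theta\wedge\bigwedge_{l\ne j}\omega_l=\int_\T\bar\Theta\wedge\bigwedge_{l\ne j}\omega_l<\infty .
\]
So the restriction of $\pi$ to almost every coordinate line $\C^*$ has finite area, and is therefore rational. A meromorphic function that is rational on almost every line in each coordinate direction is rational, by the theorem of Hurwitz and Weierstrass.
\end{proof}

\subsection{Birationality and the lifts}

\begin{lem}\label{cosets}
Let $A$ be an affine transformation of an algebraic torus or an abelian variety, and suppose that no eigenvalue of its linear part is a root of unity. Then every irreducible $A$-periodic subvariety $Y$ is a coset of a connected algebraic subgroup.
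\end{lem}

\begin{proof}
Let $S$ be the identity component of the stabilizer of $Y$. The variety $Y/S$ is of logarithmic general type \cite{Ab}, so its automorphism group is finite \cite{Ii}. Hence a power of $A$ fixes $Y/S$ pointwise. The fixed points of this power in the quotient group are isolated, so $Y/S$ is a point.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Fix $A\in\tilde G$ whose eigenvalues have distinct moduli, none equal to $1$. Let $g\in G$, and consider the closure in $\T\times\T$ of the set $\{(z,z'):\pi(z')=g\pi(z)\}$. It has finitely many components that dominate both factors, and they have dimension $n$. Since $G$ is abelian, they are permuted by $A\times A$.

By Lemma~\ref{cosets} each of these components is a coset. Its tangent space is the graph of a linear isomorphism that commutes with a power of the linear part of $A$. This isomorphism is therefore diagonal. So the component is the image of the graph of a diagonal affine map $\tilde g$ of $\C^n$ with $\Phi\circ\tilde g=g\circ\Phi$.

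For $g=\Id$ this says that $F$ acts transitively on the general fibre of $\pi$. Thus $\T/F\dto X$ is birational. For general $g$, the map $\tilde g$ normalizes $\Gamma$ and hence $\Lambda$. It therefore descends to an affine transformation of $\T$. This proves (1).

Let $\KK$ be the $\Q$-algebra generated by the linear parts of all lifts. It consists of diagonal matrices and acts faithfully on $\Lambda\otimes\Q$. The kernel in $V$ of any of its elements is rational and invariant, and is a sum of some of the $V_i$. By Proposition~\ref{group}(4) this kernel is $0$ or $V$. So $\KK$ is a number field.

The decomposition $\Lambda\otimes\R=\bigoplus V_i$ shows that the archimedean places of $\KK$ are given by the $n$ diagonal entries. They are distinct because the $\theta_i$ are distinct. The linear parts of the lifts are units, and they form a group of rank $n-1$. By Dirichlet's theorem it has finite index in the group of all units.

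The group $F$ embeds in $\KK^*$ through linear parts, so it is cyclic. If it is non-trivial, its generator has no eigenvalue $1$ and therefore has a fixed point. We take this point as the origin of $\T$. This proves (2).

If $\T=(\C^*)^n$, all diagonal entries are real. So $\KK$ is totally real of degree $n$ and $F\subset\{\pm1\}$, which is (3).

Finally, by Lemma~\ref{cosets} an irreducible subvariety with finite orbit is a coset of a connected algebraic subgroup. The Lie algebra of this subgroup is invariant under a power of $A$, so it is a sum of coordinate axes. Its intersection with $V$ is rational. By Proposition~\ref{group}(4) the subgroup is trivial or equals $\T$. This proves (4).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab} D. Abramovich, {\em Subvarieties of semiabelian varieties}, Compositio Math. {\bf 90} (1994), 37--52.

\bibitem{Am} E. Amerik, {\em Existence of non-preperiodic algebraic points for a rational self-map of infinite order}, Math. Res. Lett. {\bf 18} (2011), 251--256.

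\bibitem{ALP} E. Araujo, Y. Lima and M. Poletti, {\em Symbolic dynamics for nonuniformly hyperbolic maps with singularities in high dimension}, Mem. Amer. Math. Soc. {\bf 301} (2024).

\bibitem{BDJK} J. Bell, J. Diller, M. Jonsson and H. Krieger, {\em Birational maps with transcendental dynamical degree}, Proc. London Math. Soc. {\bf 128} (2024).

\bibitem{BRHW} A. Brown, F. Rodriguez Hertz and Z. Wang, {\em Smooth ergodic theory of $\Z^d$-actions}, J. Mod. Dyn. {\bf 19} (2023), 455--540.

\bibitem{CD} S. Cantat and C. Dupont, {\em Automorphisms of surfaces: Kummer rigidity and measure of maximal entropy}, J. Eur. Math. Soc. {\bf 22} (2020), 1289--1351.

\bibitem{DF} N.-B. Dang and C. Favre, {\em Intersection theory of nef b-divisor classes}, Compositio Math. {\bf 158} (2022), 1563--1594.

\bibitem{dT} H. De Th\'elin, {\em Sur les exposants de Lyapounov des applications m\'eromorphes}, Invent. Math. {\bf 172} (2008), 89--116.

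\bibitem{DHZ} T.-C. Dinh, F. Hu and D.-Q. Zhang, {\em Compact K\"ahler manifolds admitting large solvable groups of automorphisms}, Adv. Math. {\bf 281} (2015), 333--352.

\bibitem{DN} T.-C. Dinh and V.-A. Nguy\^en, {\em Comparison of dynamical degrees for semi-conjugate meromorphic maps}, Comment. Math. Helv. {\bf 86} (2011), 817--840.

\bibitem{DS1} T.-C. Dinh and N. Sibony, {\em Sur les endomorphismes holomorphes permutables de $\PP^k$}, Math. Ann. {\bf 324} (2002), 33--70.

\bibitem{DS2} T.-C. Dinh and N. Sibony, {\em Groupes commutatifs d'automorphismes d'une vari\'et\'e k\"ahl\'erienne compacte}, Duke Math. J. {\bf 123} (2004), 311--328.

\bibitem{DS3} T.-C. Dinh and N. Sibony, {\em Une borne sup\'erieure pour l'entropie topologique d'une application rationnelle}, Ann. of Math. {\bf 161} (2005), 1637--1644.

\bibitem{EK} M. Einsiedler and A. Katok, {\em Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. {\bf 56} (2003), 1184--1221.

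\bibitem{FW} C. Favre and E. Wulcan, {\em Degree growth of monomial maps and McMullen's polytope algebra}, Indiana Univ. Math. J. {\bf 61} (2012), 493--524.

\bibitem{Gu} B. M. Gurevich, {\em Shift entropy and Markov measures in the space of paths of a countable graph}, Dokl. Akad. Nauk SSSR {\bf 192} (1970), 963--965.

\bibitem{Ii} S. Iitaka, {\em Algebraic geometry}, Graduate Texts in Math. {\bf 76}, Springer, 1982.

\bibitem{JP} M. Jarnicki and P. Pflug, {\em Separately analytic functions}, EMS Tracts in Math. {\bf 16}, 2011.

\bibitem{JR} M. Jonsson and P. Reschke, {\em On the complex dynamics of birational surface maps defined over number fields}, J. Reine Angew. Math. {\bf 744} (2018), 275--297.

\bibitem{KKRH} B. Kalinin, A. Katok and F. Rodriguez Hertz, {\em Nonuniform measure rigidity}, Ann. of Math. {\bf 174} (2011), 361--400.

\bibitem{KRH} A. Katok and F. Rodriguez Hertz, {\em Arithmeticity and topology of smooth actions of higher rank abelian groups}, J. Mod. Dyn. {\bf 10} (2016), 135--172; arXiv:1305.7262.

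\bibitem{KS} A. Katok and J.-M. Strelcyn, with F. Ledrappier and F. Przytycki, {\em Invariant manifolds, entropy and billiards; smooth maps with singularities}, Lecture Notes in Math. {\bf 1222}, Springer, 1986.

\bibitem{KL} J. Koll\'ar and M. Larsen, {\em Quotients of Calabi--Yau varieties}, in Algebra, arithmetic, and geometry, Vol. II, Progr. Math. {\bf 270} (2009), 179--211.

\bibitem{LY} F. Ledrappier and L.-S. Young, {\em The metric entropy of diffeomorphisms, II}, Ann. of Math. {\bf 122} (1985), 540--574.

\bibitem{Si} J. Silverman, {\em Geometric and arithmetic properties of the H\'enon map}, Math. Z. {\bf 215} (1994), 237--250.

\bibitem{Siu} Y.-T. Siu, {\em Techniques of extension of analytic objects}, Marcel Dekker, 1974.

\bibitem{Xie} J. Xie, {\em Algebraic dynamics and recursive inequalities}, preprint, 2024.

\bibitem{Zh} D.-Q. Zhang, {\em $n$-dimensional projective varieties with the action of an abelian group of rank $n-1$}, Trans. Amer. Math. Soc. {\bf 368} (2016); arXiv:1412.5779.

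\bibitem{Zho} G. Zhong, {\em Compact K\"ahler threefolds with the action of an abelian group of maximal rank}, arXiv:2003.03760.

\end{thebibliography}
\end{document}
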